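\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,array}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Car}{\mathcal{C}}
\newcommand{\Wal}{\mathcal{W}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Local decay and divergence of Fourier series]{Failure of local decay for the Carleson operator and divergence of Fourier series in $L\sqrt{\log L}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a function in $L\sqrt{\log L}$ whose Fourier series diverges almost everywhere. More generally, the class $\varphi(L)$ contains such a function whenever
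\begin{equation*}
\varphi(u)=o\big(u\sqrt{\log u\,\log\log\log u}\,\big),\qquad u\to\infty.
\end{equation*}
The previous condition, due to Konyagin, was $\varphi(u)=o(u\sqrt{\log u/\log\log u})$. For the Walsh system we obtain almost everywhere divergence whenever
\begin{equation*}
\varphi(u)=o\big(u(\log u)^{3/4}\big),
\end{equation*}
which raises Bochkarev's exponent $1/2$. In the same ranges the Orlicz maximal operators give no local control of the Carleson and Walsh--Carleson operators: the level set function, which decays exponentially for Calder\'on--Zygmund operators, does not decay at all.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

One way of measuring how singular an operator is consists in finding the smallest maximal function that controls it. For Calder\'on--Zygmund operators the Hardy--Littlewood maximal operator $M$ is enough. Coifman and Fefferman \cite{CF} proved this in norm, and it is also true in the following local form \cite{Kar}.

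\begin{theorem}[Karagulyan]\label{thm:kar}
Let $T^*$ be the maximal truncation of a Calder\'on--Zygmund operator. There are $c,\alpha>0$ such that, for every cube $Q$ and every bounded $f$ supported in $Q$,
\begin{equation*}
|\{x\in Q: T^*f(x)>t\,Mf(x)\}|\le c\,e^{-\alpha t}|Q|,\qquad t>0.
\end{equation*}
\end{theorem}

Ortiz-Caraballo, P\'erez and Rela \cite{OPR} showed that this is one instance of a general pattern. They found a control operator and a rate of decay for square functions, for vector valued and multilinear operators, and for commutators with $BMO$ functions. In the last case $M$ has to be replaced by $M\circ M$, which is comparable to the Orlicz maximal operator $M_{L\log L}$.

These estimates descend from an inequality of Hunt \cite{Hunt72} for the conjugate function, which came out of Carleson's work on Fourier series \cite{Carleson}. For the operator behind that work,
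\begin{equation*}
\Car f(x)=\sup_{N\ge0}|S_Nf(x)|,\qquad S_Nf(x)=\sum_{|n|\le N}\hat f(n)e^{2\pi inx},
\end{equation*}
the right control operator is still unknown. The same is true of the maximal partial sum operator $\Wal$ of the Walsh--Paley system. The Orlicz maximal operator $M_\Phi$ does the job for $\Phi(u)=u^r$, $r>1$; see \cite{GMS} and \cite{DL} for good--$\lambda$ and local oscillation estimates. The question is how close to $L^1$ one can go. If $\Phi$ is doubling and
\begin{equation}\label{eq:level}
\sup_f|\{x\in\T:\Car f(x)>t\,M_\Phi f(x)\}|
\end{equation}
tends to zero as $t\to\infty$, however slowly, then all Fourier series in $\Phi(L)$ converge almost everywhere. So we are facing the endpoint problem for Carleson's theorem.

On the positive side, the results of Carleson, Hunt \cite{Hunt68} and Sj\"olin \cite{Sjolin} were extended by Antonov \cite{Antonov} to the class $L\log L\log\log\log L$. The Walsh case is in \cite{SS}. On the negative side, Kolmogorov \cite{Kolmogorov} found an integrable function with an almost everywhere divergent Fourier series. Konyagin \cite{Kon00} produced divergent series in $\varphi(L)$ for every $\varphi(u)=o(u\sqrt{\log u/\log\log u})$, and Bochkarev \cite{Bochkarev} did so for the Walsh system when $\varphi(u)=o(u\sqrt{\log u})$. Their examples diverge at every point, and as far as we know no smaller Orlicz classes were known to allow divergence on a set of positive measure. These two theorems made $L\sqrt{\log L}$ a natural candidate for the endpoint space. We refer to \cite{Kon06} and \cite{Lie} for discussions of the problem.

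In this paper we show that $L\sqrt{\log L}$ is not a space of convergence for either system. For the Walsh system even the exponent $1/2$ is wrong. Table~\ref{table} shows the situation. A gap remains between the divergence and the convergence theorems, and we do not know whether the exponent $1/2$ can be raised in the trigonometric case.

\begin{table}[h]
\renewcommand{\arraystretch}{1.6}
\begin{tabular}{|l|c|c|}
\hline
 & Trigonometric system & Walsh system\\
\hline
Divergence, \cite{Kon00}, \cite{Bochkarev} & $o\big(\sqrt{\log u/\log\log u}\,\big)$ & $o\big(\sqrt{\log u}\,\big)$\\
\hline
Divergence, this paper & $o\big(\sqrt{\log u\,\log\log\log u}\,\big)$ & $o\big((\log u)^{3/4}\big)$\\
\hline
Convergence, \cite{Antonov}, \cite{SS} & $\log u\,\log\log\log u$ & $\log u\,\log\log\log u$\\
\hline
\end{tabular}
\vspace{.3cm}
\caption{Behavior in $\varphi(L)$ according to the size of $\varphi(u)/u$}\label{table}
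\end{table}

Let us describe the method. As in Kolmogorov's example, the fine structure of the support of $f$ is used to store functions of the coarse position. Storing $D$ functions costs $\log(\|f\|_\infty/\|f\|_1)\approx D$, and a suitable modulation then makes $f$ look, at coarse scales, like any prescribed product of them. We therefore need few functions such that, for most $x$, some product has a large singular integral at $x$. The obstacle is that a long product tends to have mean zero, so that the fine factors erase the contribution of the coarse ones. We use $B$ factors, each essentially equal to $1$ outside a set of measure about $1/B$. Each factor is chosen from a list of about $B$ candidates, one of which is adapted to $x$. This gives partial sums of size $B$ with $D\approx B^2$. The device is akin to the comparison of strings by fingerprints in communication complexity \cite{KN}.

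Two different ideas lead beyond $\sqrt D$. A Walsh partial sum can select martingale differences. We exploit this by building each factor from a majority vote, whose martingale is well known to have large variation, and we gain another $\sqrt B$. Trigonometric partial sums do not have this freedom. There we let the same mass act at many different densities and superpose independent copies, using that $L^{1,\infty}$ is not normable. Lie \cite{Lie} used this defect of $L^{1,\infty}$ to gain an iterated logarithm in lower bounds for the lacunary Carleson operator.

Section \ref{sec:statements} contains the statements and Section \ref{sec:prelim} the definitions and general tools. The Walsh construction, which is the simpler one, is in Section \ref{sec:walsh}. The trigonometric one is in Section \ref{sec:trig}.

\section{Statement of the main results}\label{sec:statements}

We denote by $\Psi_\Car$ and $\Psi_\Wal$ two convex functions, defined in Section \ref{sec:prelim}, such that for large $u$
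\begin{equation*}
\Psi_\Car(u)\approx u\sqrt{\log u\,\log\log\log u},\qquad \Psi_\Wal(u)\approx u(\log u)^{3/4}.
\end{equation*}

\medskip
\textbf{$\bullet$ The key estimates: polynomials with large partial sums.}

\begin{theorem}\label{thm:keyW}
Let $B\ge2$ be a power of two. There is a Walsh polynomial $f$ with $0\le f\le 2^{4B^2}$ and $\int f=1$ such that
\begin{equation*}
|\{x\in\T:\Wal f(x)>B^{3/2}/22\}|\ge 1-11/B.
\end{equation*}
\end{theorem}

\begin{theorem}\label{thm:keyC}
There are trigonometric polynomials $f_K$ with $\sup_K\int\Psi_\Car(|f_K|)<\infty$ such that, as $K\to\infty$,
\begin{equation*}
\|f_K\|_1\to0\qquad\text{and}\qquad|\{x\in\T:\Car f_K(x)>1/2000\}|\to1.
\end{equation*}
\end{theorem}

\medskip
$\bullet$ Divergence of Fourier series.

\begin{theorem}\label{thm:divC}
Let $\varphi:[0,\infty)\to[0,\infty)$ be nondecreasing, with
\begin{equation*}
\varphi(u)=o\big(u\sqrt{\log u\,\log\log\log u}\,\big),\qquad u\to\infty.
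\end{equation*}
There is a real function $f\in L^1(\T)$ with $\int\varphi(|f|)<\infty$ and $\Car f=\infty$ almost everywhere. In particular, there is such a function in $L\sqrt{\log L}$.
\end{theorem}

\medskip
$\bullet$ Divergence of Walsh series.

\begin{theorem}\label{thm:divW}
Let $\varphi:[0,\infty)\to[0,\infty)$ be nondecreasing, with
\begin{equation*}
\varphi(u)=o\big(u(\log u)^{3/4}\big),\qquad u\to\infty.
\end{equation*}
There is a real function $f\in L^1(\T)$ with $\int\varphi(|f|)<\infty$ and $\Wal f=\infty$ almost everywhere.
\end{theorem}

\medskip
$\bullet$ Local decay and Coifman--Fefferman inequalities.

\begin{theorem}\label{thm:decay}
Let $T$ be $\Car$ or $\Wal$, and let $\Phi$ be a Young function with $\Phi=o(\Psi_T)$ at infinity. Then
\begin{equation*}
\sup_{f\in L^\infty}|\{x\in\T:Tf(x)>t\,M_\Phi f(x)\}|=1\qquad\text{for every }t>0.
\end{equation*}
Moreover, the inequality $\|Tf\|_p\le C\|M_\Phi f\|_p$ fails for every $0<p<1$.
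\end{theorem}

\medskip
$\bullet$ Weak type norms.

\smallskip
The weak $(p,p)$ norms of both operators are $O(1/(p-1))$ as $p\to1$; see \cite{DP}, \cite{DF}. The constructions give the following lower bounds.

\begin{theorem}\label{thm:weak}
There is $c>0$ such that, for $1<p\le2$,
\begin{equation*}
\|\Car\|_{L^p\to L^{p,\infty}}\ge\frac{c}{(p-1)^{1/2}},\qquad
\|\Wal\|_{L^p\to L^{p,\infty}}\ge\frac{c}{(p-1)^{3/4}}.
\end{equation*}
\end{theorem}

\section{Preliminaries and notation}\label{sec:prelim}

We identify $\T$ with $[0,1)$ and write $e(t)=e^{2\pi it}$. All tori carry normalized Lebesgue measure. The letter $C$ denotes an absolute constant, unless a dependence is indicated.

\subsection{Orlicz functions}
Put
\begin{equation*}
\omega_\Car(u)=\big(\log(e+u)\,\log\log\log(e^{e^e}+u)\big)^{1/2},\qquad \omega_\Wal(u)=(\log(e+u))^{3/4},
\end{equation*}
and $\Psi_T(u)=\int_0^u\omega_T$ for $T=\Car,\Wal$. Each $\omega_T$ is increasing and satisfies $\omega_T(2u)\le2\omega_T(u)$. Hence $\Psi_T$ is convex and
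\begin{equation}\label{eq:Psi}
\tfrac14u\,\omega_T(u)\le\Psi_T(u)\le u\,\omega_T(u),\qquad\Psi_T(2u)\le4\Psi_T(u).
\end{equation}

A Young function is a convex unbounded function $\Phi:[0,\infty)\to[0,\infty)$ with $\Phi(0)=0$. Its maximal operator is
\begin{equation*}
M_\Phi f(x)=\sup_{I\ni x}\ \inf\Big\{\lambda>0:\frac1{|I|}\int_I\Phi(|f|/\lambda)\le1\Big\},
\end{equation*}
where $I$ runs over the arcs of $\T$. If $M_\Phi f(x)>\lambda$, then $M(\Phi(|f|/\lambda))(x)>1$. So the weak type of $M$ gives
\begin{equation}\label{eq:MPhi}
|\{M_\Phi f>\lambda\}|\le C\int\Phi(|f|/\lambda).
\end{equation}

\subsection{Walsh series}
For $x=\sum_{k\ge1}x_k2^{-k}$ and $N=\sum_{k\ge1}N_k2^{k-1}$, with binary digits $x_k$ and $N_k$, let $r_k(x)=(-1)^{x_k}$ and $w_N=\prod_kr_k^{N_k}$. We write
\begin{equation*}
W_Nf=\sum_{0\le n<N}\langle f,w_n\rangle w_n,\qquad\Wal f=\sup_N|W_Nf|.
\end{equation*}
The Walsh polynomials are the functions of finitely many digits. Let $E_k$ be the conditional expectation given $x_1,\dots,x_k$. Then $\Delta_k=E_k-E_{k-1}$ is the projection onto the span of $\{w_n:2^{k-1}\le n<2^k\}$. We have $n<N$ exactly when $N_k=1$ at the last digit $k$ where $n$ and $N$ differ. This gives Paley's identity
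\begin{equation}\label{eq:paley}
W_Nf=w_N\sum_{k\ge1}N_k\,\Delta_k(w_Nf).
\end{equation}

\subsection{The conjugate function in several variables}
The conjugate function of $u\in L^2(\T)$ is
\begin{equation*}
\tilde u(\theta)=\mathrm{p.v.}\int_0^1u(y)\cot\pi(\theta-y)\,dy,
\end{equation*}
with Fourier multiplier $-i\sgn n$. For $m\in\Z^d$ let $e_m(z)=e(m\cdot z)$, and let $\sgn m$ be the sign of the \emph{last} nonzero coordinate of $m$, with $\sgn0=0$. We denote by $H$ the operator on $L^2(\T^d)$ with multiplier $-i\sgn m$. Testing on characters shows that
\begin{equation}\label{eq:H}
HG=\sum_{k=1}^dH_k\Big(\int G\,dz_{k+1}\cdots dz_d\Big),
\end{equation}
where $H_k$ is conjugation in the variable $z_k$. Thus the order of the variables matters. The following three rules are immediate from \eqref{eq:H} and hold almost everywhere. In the last two, $z=(z',z'')$, where $z'$ is an initial group of variables.

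\begin{enumerate}
\item[(R1)] If $G(z)=\prod_ku_k(z_k)$, then
\begin{equation*}
HG(z)=\sum_k\Big(\prod_{j<k}u_j(z_j)\Big)\,\tilde u_k(z_k)\,\prod_{j>k}\int u_j.
\end{equation*}
\item[(R2)] At points where $G(z',\cdot)\equiv0$ we have $HG(z)=H\big(\int G\,dz''\big)(z')$.
\item[(R3)] If $G(z)=e_m(z')G_1(z'')$, then $|HG(z)-e_m(z')HG_1(z'')|\le\|G_1\|_1$.
\end{enumerate}

We define
\begin{equation*}
\mathcal HF(z)=\sup_{n\in\Z^d}|H(e_{-n}F)(z)|.
\end{equation*}
Lower bounds for $\mathcal H$ pass to $\Car$ by a classical lacunary substitution, used for instance in \cite{Bourgain}.

\begin{lemma}\label{lem:transfer}
Let $F\in L^\infty(\T^d)$, let $\lambda,\varepsilon>0$, and put
\begin{equation*}
\Omega=\{z:F(z)=0,\ \mathcal HF(z)>2\lambda+\|F\|_1\}.
\end{equation*}
There is a trigonometric polynomial $f$ on $\T$ with $|\{\Car f>\lambda\}|>|\Omega|-\varepsilon$ and
\begin{equation*}
\|f\|_\infty\le\|F\|_\infty,\quad\|f\|_1\le\|F\|_1+\varepsilon,\quad\int\Psi_\Car(|f|)\le\int\Psi_\Car(|F|)+\varepsilon.
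\end{equation*}
\end{lemma}

\begin{proof}
Let $P_n$ be the projection onto the frequencies $m$ with $\sgn(m-n)<0$. If $G=e_{-n}F$, then
\begin{equation*}
e_{-n}P_nF=\tfrac12\big(G-\hat G(0)-iHG\big).
\end{equation*}
Hence $\sup_n|P_nF|>\lambda$ almost everywhere on $\Omega$. So there is a finite set $\mathcal N\subset\Z^d$ with
\begin{equation}\label{eq:finite}
\big|\big\{\max_{n\in\mathcal N}|P_nF|>\lambda\big\}\big|>|\Omega|-\varepsilon.
\end{equation}
The Fej\'er means of $F$ converge to $F$ in $L^2$, so those of large order also satisfy \eqref{eq:finite}. By Jensen's inequality, passing to a Fej\'er mean does not increase $\|F\|_\infty$, $\|F\|_1$ or $\int\Psi_\Car(|F|)$. We may therefore assume that $F$ is a polynomial satisfying \eqref{eq:finite}. Let $\Sigma$ be the union of its spectrum and $\mathcal N$.

For a large integer $R$ let $v=(1,R,\dots,R^{d-1})$. Then $\sgn((m-n)\cdot v)=\sgn(m-n)$ for $m,n\in\Sigma$. Choose an integer $A$ with $A+m\cdot v\ge1$ on $\Sigma$, and put $f(x)=e(Ax)F(xv)$. We obtain
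\begin{equation*}
S_{A+n\cdot v-1}f(x)=e(Ax)\,(P_nF)(xv),\qquad n\in\mathcal N.
\end{equation*}
For each fixed $m\ne0$ we have $m\cdot v\ne0$ when $R$ is large. Thus the image of Lebesgue measure under $x\mapsto xv$ converges weakly to Lebesgue measure on $\T^d$ as $R\to\infty$. The set in \eqref{eq:finite} is open and the functions $|F|$ and $\Psi_\Car(|F|)$ are continuous, so any large $R$ works.
\end{proof}

\subsection{From polynomials to divergence}
The following proposition reduces Theorems \ref{thm:divC}, \ref{thm:divW} and \ref{thm:decay} to the key estimates. Its first part is the usual gliding hump argument.

\begin{proposition}\label{pro:hump}
Let $T$ be $\Car$ or $\Wal$. Suppose that there are $c>0$ and polynomials $f_n$ in the corresponding system such that
\begin{equation}\label{eq:bad}
\sup_n\int\Psi_T(|f_n|)<\infty,\qquad\|f_n\|_1\to0,\qquad|\{Tf_n>c\}|\to1.
\end{equation}
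Then, for every nonnegative nondecreasing $\varphi=o(\Psi_T)$, there is a real $f\in L^1$ with $\int\varphi(|f|)<\infty$ and $Tf=\infty$ almost everywhere. Also, Theorem \ref{thm:decay} holds for $T$.
\end{proposition}

\begin{proof}
For every $\varepsilon>0$ there is $C_{\varepsilon,\varphi}$ such that $\varphi(u)\le\varepsilon\Psi_T(u)+C_{\varepsilon,\varphi}u$ for $u\ge1$. By \eqref{eq:Psi} and \eqref{eq:bad}, it follows that for each fixed $\Lambda>0$
\begin{equation}\label{eq:small}
\int_{\{\Lambda|f_n|\ge1\}}\varphi(\Lambda|f_n|)\to0,\qquad n\to\infty.
\end{equation}

Let $T_N$ stand for $S_N$ or $W_N$. We choose polynomials $g_1,g_2,\dots$ inductively. Given $g_1,\dots,g_{k-1}$, put $A_k=\sup_N\|T_N(g_1+\dots+g_{k-1})\|_\infty$, which is finite. Take an integer $d_k\ge d_{k-1}$, where $d_0=0$, such that $T_Ng_j=g_j$ for $j<k$ and $N\ge d_k$. Let $g_k=c^{-1}(A_k+k+1)f_n$, with $n$ so large that
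\begin{equation*}
(2d_k+1)\|g_k\|_1\le2^{-k},\qquad\int_{\{2^k|g_k|\ge1\}}\varphi(2^k|g_k|)\le2^{-k},
\end{equation*}
and the set $\Omega_k=\{Tg_k>A_k+k+1\}$ has measure at least $1-2^{-k}$.

Let $g=\sum_kg_k$. The series converges in $L^1$ and absolutely almost everywhere. At a point of absolute convergence there is $k$ with $2^k|g_k|\ge|g|$. Therefore $\int\varphi(|g|)\le\varphi(1)+1$.

If $x\in\Omega_k$, there is $N\le d_{k+1}$ with $|T_Ng_k(x)|>A_k+k+1$. For $j>k$ we have $|T_Ng_j|\le(2N+1)\|g_j\|_1\le2^{-j}$. Hence $|T_Ng(x)|\ge k$, and $Tg=\infty$ almost everywhere by the Borel--Cantelli lemma.

To get a real function, consider $f=\frac12(\re g+\alpha\im g)$ with $0\le\alpha\le1$, so that $|f|\le|g|$. At a point where $Tg=\infty$ there is at most one $\alpha$ for which $Tf<\infty$. By Fubini's theorem, almost every $\alpha$ gives the required function.

Finally, let $\Phi=o(\Psi_T)$ be a Young function. Since $\Phi(u)\le\Phi(1)u$ for $u\le1$, \eqref{eq:small} gives $\int\Phi(\Lambda|f_n|)\to0$ for every $\Lambda$. By \eqref{eq:MPhi}, $M_\Phi f_n\to0$ in measure, and thus $|\{Tf_n>tM_\Phi f_n\}|\to1$ for every $t$. By \eqref{eq:MPhi} and convexity we also have $|\{M_\Phi f_n>\lambda\}|\le C\lambda^{-1}\int\Phi(|f_n|)$ for $\lambda\ge1$. So $\|M_\Phi f_n\|_p\to0$ for $0<p<1$, while $\liminf\|Tf_n\|_p\ge c$.
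\end{proof}

\section{First construction, proofs for the Walsh system}\label{sec:walsh}

\subsection{Storing functions in the fine digits}

\begin{lemma}\label{lem:store}
Let $\beta_1,\dots,\beta_D$ be functions of the first $L$ digits with values $\pm1$, and let $\mathcal G$ be the set of all their products. For every integer $\nu\ge1$ there is a Walsh polynomial $f$ with $0\le f\le2^{\nu+L+D}$ and $\int f=1$ such that, outside a set of measure $2^{-\nu}$,
\begin{equation*}
\Wal f(x)\ge\frac12\max_{g\in\mathcal G}\sum_{k=1}^L|\Delta_kg(x)|.
\end{equation*}
\end{lemma}

\begin{proof}
Put
\begin{equation*}
f=\prod_{k=1}^\nu(1+r_{L+k})\ \prod_{k=1}^L(1+r_k\,r_{L+\nu+k})\ \prod_{a=1}^D(1+\beta_a\,r_{2L+\nu+a}).
\end{equation*}
Each factor takes the values $0$ and $2$. It involves exactly one digit of index larger than $L$, which appears in no other factor, and it has mean $1$ in that digit. Hence $E_Lf=1$.

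Let $g=\prod_{a\in A}\beta_a$, where $A\subset\{1,\dots,D\}$, and let $I\subset\{1,\dots,L\}$. Define $N$ by
\begin{equation*}
w_N=\prod_{k\in I}r_k\,r_{L+\nu+k}\ \prod_{a\in A}r_{2L+\nu+a}.
\end{equation*}
Where $f\ne0$ we have $w_N=g$. Therefore $w_Nf=gf$ and $E_L(w_Nf)=g$, so $\Delta_k(w_Nf)=\Delta_kg$ for $k\le L$.

Suppose that the digits $x_{L+1},\dots,x_{L+\nu}$ are not all zero. Then $f$ vanishes on the dyadic interval of length $2^{-L-\nu}$ containing $x$, so $\Delta_k(w_Nf)(x)=0$ for $k>L+\nu$. Since $N_k=0$ for $L<k\le L+\nu$, identity \eqref{eq:paley} becomes
\begin{equation*}
W_Nf(x)=w_N(x)\sum_{k\in I}\Delta_kg(x).
\end{equation*}
It remains to take for $I$ the indices of the positive differences or those of the negative ones, whichever give the larger sum in absolute value.
\end{proof}

\subsection{Proof of the key estimate}

\begin{proof}[Proof of Theorem \ref{thm:keyW}]
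Let $B=2^\nu$ and $L=B(\nu+B)$. Split the first $L$ digits into $B$ consecutive blocks of length $\nu+B$. The first $\nu$ digits of block $b$ define an \emph{address} $a_b(x)\in\{0,\dots,B-1\}$. Let $V_b$ be the set of indices of the remaining $B$ digits of the block, and define the majority function
\begin{equation*}
m_b(x)=1\quad\text{if }\sum_{k\in V_b}r_k(x)\ge0,\qquad m_b(x)=-1\quad\text{otherwise}.
\end{equation*}
We apply Lemma \ref{lem:store} to the $D=B^2$ functions
\begin{equation*}
\beta_{b,j}(y)=\begin{cases}m_b(y)&\text{if }a_b(y)=j,\\ 1&\text{if }a_b(y)\ne j,\end{cases}
\qquad1\le b\le B,\quad0\le j<B.
\end{equation*}
Since $\nu+L+D\le4B^2$, the resulting polynomial satisfies $0\le f\le2^{4B^2}$.

Fix $x$ and take $g=\prod_b\beta_{b,a_b(x)}$. Its factors depend on different blocks, and $\int\beta_{b,j}\ge1-1/B$ because $\int m_b\ge0$. If $k\in V_b$, then the first $k-1$ digits determine all the earlier blocks and the address of block $b$. Hence
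\begin{equation*}
\Delta_kg(x)=\Big(\prod_{b'<b}m_{b'}(x)\Big)\,\Delta_km_b(x)\,\prod_{b'>b}\int\beta_{b',a_{b'}(x)}(y)\,dy.
\end{equation*}
The last product is at least $(1-1/B)^{B-1}\ge1/e$. So, outside a set of measure $1/B$,
\begin{equation}\label{eq:WY}
\Wal f\ge\frac1{2e}\sum_{b=1}^BY_b,\qquad\text{where }Y_b=\sum_{k\in V_b}|\Delta_km_b|.
\end{equation}

The functions $Y_b$ are independent. Let $R=\sum_{k\in V_b}r_k$, so that $\int R^2=B$ and $\int R^4\le3B^2$. By H\"older's inequality $\int|R|\ge\sqrt{B/3}$. Since $\Delta_kr_k=r_k$,
\begin{equation*}
\int Y_b\ge\sum_{k\in V_b}\int r_k\,\Delta_km_b=\int R\,m_b=\int|R|\ge\sqrt{B/3}.
\end{equation*}
Also $\int Y_b^2\le B\sum_k\|\Delta_km_b\|_2^2\le B$. Thus $\sum_bY_b$ has mean at least $B^{3/2}/\sqrt3$ and variance at most $B^2$. By Chebyshev's inequality, $\sum_bY_b\ge B^{3/2}/4$ outside a set of measure $10/B$. As $8e<22$, the theorem follows from \eqref{eq:WY}.
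\end{proof}

\subsection{Proofs of the consequences}
Let $f$ be the polynomial of Theorem \ref{thm:keyW} and put $f_B=B^{-3/2}f$. Then $\|f_B\|_1=B^{-3/2}$ and $|\{\Wal f_B>1/22\}|\to1$. By \eqref{eq:Psi},
\begin{equation*}
\int\Psi_\Wal(f_B)\le B^{-3/2}\,\omega_\Wal(2^{4B^2})\le C.
\end{equation*}
Proposition \ref{pro:hump} now gives Theorem \ref{thm:divW} and the Walsh case of Theorem \ref{thm:decay}.

For Theorem \ref{thm:weak} it is enough to consider $p$ close to $1$, since constant functions show that both norms are at least $1$. Let $p'=p/(p-1)$, and let $B$ be the largest power of two with $B^2\le p'$. Then $\|f\|_p\le\|f\|_\infty^{1/p'}\le16$, while $\Wal f>B^{3/2}/22$ on a set of measure at least $1/2$. This proves the bound for $\Wal$. \qed

\section{Second construction, proofs for the trigonometric system}\label{sec:trig}

By Lemma \ref{lem:transfer} we may work on a torus of high dimension. We first describe one factor, then a model built from many factors, and finally a superposition of models.

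\subsection{One variable}
Let $h\ge10$ be an integer and let $I_j=[\frac j{4h},\frac{j+1}{4h})$ for $0\le j<h$. Define
\begin{equation*}
\tau(y)=2^{-j}\quad\text{for }y\in I_j,\qquad\tau(y)=0\quad\text{for }y\in[\tfrac14,1).
\end{equation*}
We call $\theta\in\T$ \emph{active} if $\theta\in I_j$ with $j\le h-3$, and in that case we put $N(\theta)=2^{j+1}$. Otherwise we put $N(\theta)=0$. The active points form a set of measure at least $1/5$, and $0\le N(\theta)\le2^h$. Let
\begin{equation*}
u_\theta(y)=e\big(-N(\theta)\tau(y)\big).
\end{equation*}
If $\theta$ is not active, then $u_\theta\equiv1$.

\begin{lemma}\label{lem:one}
If $\theta$ is active, then
\begin{equation*}
u_\theta(\theta)=1,\qquad\Big|1-\int u_\theta\Big|\le\frac2h,\qquad|\tilde u_\theta(\theta)|\le2,\qquad\re\tilde u_\theta(\theta)\ge\frac16.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\theta\in I_j$. The number $N(\theta)\tau(y)$ is an integer unless $y\in I_{j+1+k}$ for some $k\ge1$, in which case it equals $2^{-k}$. So $u_\theta=1$ outside these intervals, and
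\begin{equation*}
\int|1-u_\theta|\le\frac1{4h}\sum_{k\ge1}2\pi2^{-k}=\frac\pi{2h}.
\end{equation*}
Moreover,
\begin{equation*}
\tilde u_\theta(\theta)=\int(1-u_\theta(y))\cot\pi(y-\theta)\,dy.
\end{equation*}
Where $u_\theta(y)\ne1$ we have $\frac1{4h}<y-\theta<\frac14$, and hence $0<\cot\pi(y-\theta)\le4h/\pi$. This gives $|\tilde u_\theta(\theta)|\le2$, and it shows that the integrand has nonnegative real part. On $I_{j+2}$ we have $u_\theta=-1$ and $y-\theta\le\frac3{4h}$. Since $\cot\pi s\ge1/(4s)$ for $0<s\le1/4$, this interval alone contributes at least $2\cdot\frac1{4h}\cdot\frac h3=\frac16$.
\end{proof}

\subsection{The model case}
Fix integers $B,s\ge1$ and use the objects above with $h=100B$. Define two functions of integral $1$ on $\T$ by
\begin{equation*}
\rho=2\chi_{[0,1/2)},\qquad\psi=4^h\chi_{[-4^{-h}/2,\ 4^{-h}/2]}.
\end{equation*}
Since $\hat\psi(n)=\sin(\pi n4^{-h})/(\pi n4^{-h})$ for $n\ne0$,
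\begin{equation}\label{eq:psi}
1-2^{-h}\le\hat\psi(n)\le1\qquad\text{for }0\le n\le2^h.
\end{equation}

The model has two groups of variables. The \emph{position}
\begin{equation*}
x=(\theta_{1,1},\dots,\theta_{1,B},\sigma_1,\ \dots,\ \theta_{s,1},\dots,\theta_{s,B},\sigma_s)\in\T^{s(B+1)}
\end{equation*}
comes first. It consists of $s$ stages, in the order shown. It is followed by the \emph{storage} variables $t=(t_0,t_{1,1},\dots,t_{s,B})\in\T^{sB+1}$. Put
\begin{align*}
F(x,t)&=\psi(t_0-\tfrac14)\,\prod_{l=1}^s\rho(\sigma_l)\,\prod_{l=1}^s\prod_{b=1}^B\psi\big(t_{l,b}-\tau(\theta_{l,b})\big),\\
U(t)&=\psi(t_0)\prod_{l=1}^s\prod_{b=1}^B\psi(t_{l,b}).
\end{align*}
The function $U$ and the variable $t_0$ are needed only for the superposition. Both $F$ and $U$ have integral $1$. Since $s+2h(sB+1)\le401sB^2$,
\begin{equation}\label{eq:height}
0\le F\le2^{401sB^2},\qquad0\le U\le2^{401sB^2}.
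\end{equation}

Let $\ell(x)$ be the first index $l$ with $\rho(\sigma_l)=0$, and let $\ell(x)=\infty$ if there is none. Then
\begin{equation}\label{eq:ell}
|\{x:\ell(x)=l\}|=2^{-l},\qquad1\le l\le s.
\end{equation}
We say that $x$ is \emph{good} if the following three conditions hold:
\begin{enumerate}
\item[(i)] $\ell(x)\le s$;
\item[(ii)] at least $B/10$ of the points $\theta_{\ell(x),1},\dots,\theta_{\ell(x),B}$ are active;
\item[(iii)] $|\tilde\rho(\sigma_l)|\le B/1000$ for all $l$.
\end{enumerate}
By (i), $F(x,\cdot)\equiv0$ when $x$ is good. The number of active points in a given stage is independent of $\ell$, and it has mean at least $B/5$ and variance at most $B/4$. Also $\|\tilde\rho\|_2=1$. So Chebyshev's inequality gives
\begin{equation}\label{eq:good}
|\{x:x\text{ is not good}\}|\le2^{-s}+\frac{25}B+\frac{10^6s}{B^2}.
\end{equation}

\begin{lemma}\label{lem:model}
For almost every good $x$ there is a complex number $Z(x)$ with
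\begin{equation*}
|Z(x)|\ge2^{\ell(x)}B/200
\end{equation*}
and with the following property. For each $q\in\{0,1,2,3\}$ there is $n=n(x,q)\in\Z^{sB+1}$ such that $\hat U(n)\in[1-2^{-10B},1]$ and the function $G_n=\int e(-n\cdot t)F(\cdot,t)\,dt$ satisfies
\begin{equation}\label{eq:model}
HG_n(x)=\hat U(n)\,e(-q/4)\,Z(x).
\end{equation}
\end{lemma}

\begin{proof}
Write $\ell=\ell(x)$ and $u_b=u_{\theta_{\ell,b}}$. Let $n_0=q$, let $n_{\ell,b}=N(\theta_{\ell,b})$, and let $n_{l,b}=0$ for $l\ne\ell$. At most $B+1$ coordinates of $n$ are nonzero, so \eqref{eq:psi} gives
\begin{equation*}
1\ge\hat U(n)\ge1-(B+1)2^{-h}\ge1-2^{-10B}.
\end{equation*}
At a variable position $x'$, with coordinates $\theta'_{l,b}$ and $\sigma'_l$, integration in $t$ gives
\begin{equation*}
G_n(x')=\hat U(n)\,e(-q/4)\prod_{l=1}^s\rho(\sigma'_l)\prod_{b=1}^Bu_b(\theta'_{\ell,b}).
\end{equation*}
We apply (R1) and evaluate at $x'=x$. Only finitely many vectors $n$ occur, so this is legitimate for almost every $x$. We have $\rho(\sigma_l)=2$ for $l<\ell$, and $u_b(\theta_{\ell,b})=1$ for all $b$. The variables after $\sigma_\ell$ contribute nothing, because $\rho(\sigma_\ell)=0$. We obtain \eqref{eq:model} with
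\begin{equation*}
Z(x)=2^{\ell-1}\sum_{b=1}^B\tilde u_b(\theta_{\ell,b})\,\pi_b+\sum_{l=1}^\ell2^{l-1}\tilde\rho(\sigma_l)\,\pi'_l.
\end{equation*}
Here $\pi_b=\prod_{b'>b}\int u_{b'}$, while $\pi'_l=\prod_b\int u_b$ for $l<\ell$ and $\pi'_\ell=1$.

All the factors in these products have modulus at most $1$. By Lemma \ref{lem:one}, $|\pi_b-1|\le2B/h=1/50$. Hence, if $\theta_{\ell,b}$ is active,
\begin{equation*}
\re\big(\tilde u_b(\theta_{\ell,b})\,\pi_b\big)\ge\frac16-\frac2{50}\ge\frac18.
\end{equation*}
The other terms of the first sum vanish. By (ii) and (iii),
\begin{equation*}
\re Z(x)\ge2^{\ell-1}\frac B{80}-2^\ell\frac B{1000}\ge\frac{2^\ell B}{200}.\qedhere
\end{equation*}
\end{proof}

The model with one stage already gives the remaining half of Theorem \ref{thm:weak}.

\begin{proof}[Proof of Theorem \ref{thm:weak} for $\Car$]
Take $s=1$ and $B$ large. By \eqref{eq:good}, the good positions have measure at least $2/5$. If $x$ is good, then $F(x,t)=0$, and (R2) and Lemma \ref{lem:model} give $\mathcal HF(x,t)\ge B/101$ almost everywhere on this set. Lemma \ref{lem:transfer} provides a polynomial $f$ with
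\begin{equation*}
\|f\|_1\le2,\qquad\|f\|_\infty\le2^{401B^2},\qquad|\{\Car f>B/300\}|\ge1/3.
\end{equation*}
For $p$ close to $1$, let $B$ be the integer part of $\sqrt{p'/401}$. Then $\|f\|_p\le\|f\|_1^{1/p}\|f\|_\infty^{1/p'}\le4$, and the bound follows.
\end{proof}

\subsection{Proof of the key estimate}
By \eqref{eq:height}, using $s$ stages multiplies our bound for $\sqrt{\log\|F\|_\infty}$ by $\sqrt s$. By \eqref{eq:ell}, it multiplies the mean value of the gain $2^\ell B$, taken over $\ell\le s$, by $s$. This mean comes from rare positions. We make it typical by averaging many independent models.

\begin{proof}[Proof of Theorem \ref{thm:keyC}]
Let $K$ be a large integer and put
\begin{equation*}
J=2^K,\qquad s=2K,\qquad B_j=2^{2J-j}\quad(1\le j\le J).
\end{equation*}
Thus $2^J\le B_j\le4^J$. For each $j$ take the model with parameters $B_j$ and $s$, in its own variables $z^j=(x^j,t^j)$. Denote the corresponding objects by $F^j$, $U^j$ and $Z^j$. We order the variables as $z=(z^1,\dots,z^J)$ and define
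\begin{equation*}
F_j(z)=F^j(z^j)\prod_{k>j}U^k(t^k),\qquad F=\frac1J\sum_{j=1}^J\frac{F_j}{KB_j}.
\end{equation*}
The factors $U^k$ make $F_j$ almost insensitive to the frequencies used by the later models. They cost little because the $B_k$ decrease geometrically.

\medskip
\emph{Step 1: the size of $F$.} Each $F_j$ has integral $1$, so
\begin{equation}\label{eq:L1}
\|F\|_1=\frac1{JK}\sum_j\frac1{B_j}\le2^{-J}.
\end{equation}
By \eqref{eq:height},
\begin{equation*}
\log_2\|F_j\|_\infty\le802K\sum_{k\ge j}B_k^2\le1100KB_j^2.
\end{equation*}
Since $\log\log(1100KB_j^2)\le\log\log(1100K16^J)\le CK$, we get
\begin{equation*}
\omega_\Car(\|F_j\|_\infty)\le C\,(KB_j^2)^{1/2}K^{1/2}=CKB_j.
\end{equation*}
By convexity and \eqref{eq:Psi},
\begin{equation}\label{eq:orlicz}
\int\Psi_\Car(F)\le\frac1J\sum_j\int\Psi_\Car\Big(\frac{F_j}{KB_j}\Big)\le\frac1J\sum_j\frac{\omega_\Car(\|F_j\|_\infty)}{KB_j}\le C.
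\end{equation}

\medskip
\emph{Step 2: a large set.} Let $X_j=2^{\ell(x^j)}$ if $\ell(x^j)\le K$, and $X_j=0$ otherwise. These functions are independent. By \eqref{eq:ell}, $\int X_j=K$ and $\int X_j^2\le2J$. Hence
\begin{equation*}
\Big|\Big\{\sum_jX_j<JK/2\Big\}\Big|\le\frac{2J^2}{(JK/2)^2}=\frac8{K^2}.
\end{equation*}
Let $\Omega_K$ be the set of $z$ such that every $x^j$ is good and $\sum_jX_j\ge JK/2$. By \eqref{eq:good},
\begin{equation}\label{eq:Omega}
1-|\Omega_K|\le\frac8{K^2}+J\Big(4^{-K}+\frac{25}{2^J}+\frac{2\cdot10^6K}{4^J}\Big)\to0,\qquad K\to\infty.
\end{equation}
Observe that $F=0$ on $\Omega_K$.

\medskip
\emph{Step 3: the choice of the frequency.} Fix $z\in\Omega_K$, outside a null set. Given $q_1,\dots,q_J\in\{0,1,2,3\}$, let $n^j=n(x^j,q_j)$ be the vector from Lemma \ref{lem:model} for the $j$-th model. Let $n$ be the frequency with component $n^j$ in the variables $t^j$ and with component zero in all position variables. Put
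\begin{equation*}
\gamma_j=e\Big(-\sum_{k<j}n^k\cdot t^k\Big),\qquad\kappa_j=\prod_{k\ge j}\widehat{U^k}(n^k).
\end{equation*}
Then $\kappa_j$ is real and $\kappa_j\ge1-\sum_k2^{-10B_k}\ge0.99$.

The function $F_j$ does not depend on $z^1,\dots,z^{j-1}$. Rule (R3) removes these variables from $H(e_{-n}F_j)$, leaving the factor $\gamma_j$ and an error of modulus at most $1$. Next, $F^j(x^j,\cdot)\equiv0$, so (R2) allows us to integrate out all the variables after $x^j$. Integration in $z^k$, for $k>j$, gives the factor $\widehat{U^k}(n^k)$. Integration in $t^j$ gives the function $G_{n^j}$ of Lemma \ref{lem:model}. Altogether,
\begin{equation}\label{eq:piece}
\big|H(e_{-n}F_j)(z)-\kappa_j\,\gamma_j\,e(-q_j/4)\,Z^j(x^j)\big|\le1.
\end{equation}

At our fixed point $z$, the unimodular number $\gamma_j$ depends only on $q_1,\dots,q_{j-1}$. We can therefore choose $q_1,q_2,\dots,q_J$ successively so that
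\begin{equation*}
\re\big(\gamma_j\,e(-q_j/4)\,Z^j(x^j)\big)\ge\frac{|Z^j(x^j)|}{\sqrt2}\ge\frac{X_jB_j}{200\sqrt2}.
\end{equation*}
Summing \eqref{eq:piece} and using \eqref{eq:L1}, we obtain
\begin{equation*}
\mathcal HF(z)\ge\re H(e_{-n}F)(z)\ge\frac1{JK}\sum_j\Big(\frac{X_j}{300}-\frac1{B_j}\Big)\ge\frac1{600}-2^{-J}.
\end{equation*}
For large $K$ the right side exceeds $\frac1{1000}+\|F\|_1$. We apply Lemma \ref{lem:transfer} with $\lambda=1/2000$ and $\varepsilon=1/K$. By \eqref{eq:L1}, \eqref{eq:orlicz} and \eqref{eq:Omega}, the resulting polynomials $f_K$ have all the required properties.
\end{proof}

\subsection{Proofs of the consequences}
Theorem \ref{thm:keyC} is exactly hypothesis \eqref{eq:bad} for $T=\Car$. Proposition \ref{pro:hump} therefore gives Theorem \ref{thm:divC} and the trigonometric case of Theorem \ref{thm:decay}. In particular, the level set function \eqref{eq:level} is identically $1$ for the control operator $M_{L\sqrt{\log L}}$. \qed

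\end{document}
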